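\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}

\newcommand{\F}{{\bf F}}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\dv}{\mathop{\rm div}\nolimits}
\newcommand{\Prob}{\mathop{\rm Pr}\nolimits}

\title{COLORING KISSING SPHERES IN HIGH DIMENSIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\chi(d)$ be the least number of colors that suffices for every finite packing of equal balls in $d$ dimensions, if balls that touch must get different colors. It lies between $d+1$ and $k(d)+1$, where $k(d)$ is the kissing number. We prove that $\chi(d)$ grows exponentially, as $k(d)$ does. Moreover, there are packings in which every subfamily without contacts contains an exponentially small fraction of the balls. The proof uses positive definite functions, Delsarte's inequality, and algebraic curves over finite fields.
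\end{abstract}

\medskip

{\bf Keywords:} Kissing numbers, kissing graphs, chromatic number, Delsarte's method, algebraic geometry codes

\section{Introduction}

The {\it kissing graph} of a finite packing of equal balls in ${\bf R}^d$ has the balls as vertices and the touching pairs as edges. Denote by $\chi(d)$ the largest chromatic number of such a graph. No ball has more than $k(d)$ neighbors, where $k(d)$ is the kissing number, and $d+1$ balls can touch pairwise. Hence
$$d+1\leqslant\chi(d)\leqslant k(d)+1.$$

The right-hand side has a long history. Musin extended Delsarte's method to give a short proof that $k(3)=12$ \cite{Mus3} and to show that $k(4)=24$ \cite{Mus4}. In high dimensions $k(d)$ is exponential: the classical bounds are $2^{(0.2075\ldots+o(1))d}$ and $2^{(0.401\ldots+o(1))d}$ \cite{CS,KL}, and the second was recently improved \cite{OAI}. The kissing number describes what can happen around one ball. Can exponentially many contacts be interlocked so that they also force exponentially many colors?

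The coloring problem for ball packings was posed by Bagchi and Datta \cite{BD}, and the version for equal balls appears in Kalai's survey \cite{Kal}. It is the opposite of Borsuk's problem, in which the edges are the pairs at the largest distance. Chen \cite{Chen} found packings of equal balls that need $q^3+1$ colors in dimension $q^3-q^2+q$ ($q$ a prime power); see also the recent paper \cite{ILL}. By analogy with the Kahn--Kalai theorem \cite{KK} he conjectured a lower bound $c^{\sqrt d}$, allowing unequal radii. We know of no published superpolynomial lower bound.

Large degrees alone do not help. Alon \cite{Alon} constructed packings in which every ball touches $2^{\sqrt d}$ others. The algebraic geometry codes of Ashikhmin, Barg and Vl\u{a}du\c{t} \cite{ABV} give exponentially many contacts at every ball, and Kalai \cite{Kal} suggested using such codes in Borsuk's problem. But a word of the designed minimum weight in such a code has only simple zeros, so a value and a derivative at one point color the kissing graph with boundedly many colors.

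In this paper we prove that $\chi(d)\geqslant c^d$ for some $c>1$ and all large $d$. Thus $\log\chi(d)$ and $\log k(d)$ have the same order of growth. Our $c$ is very close to 1, and we obtain no new bound on $k(d)$ itself.

The idea is to use codewords whose weight is slightly above the minimum. Delsarte's inequality shows that every fairly dense set has such differences. We attach labels to the codewords, and let a pair of labels shorten the distance by exactly the excess weight, provided that it carries an algebraic certificate of this excess.

\section{$\chi(d)\geqslant c^d$}

Recall that an even real function $\kappa$ on a finite abelian group $G$ is {\em positive definite} if the matrix $(\kappa(x-x'))$ is positive semidefinite. We write $\delta$ for the indicator function of zero, and $|u|$ for the Hamming weight of a vector $u$. The {\em density} of $A\subset X$ is $|A|/|X|$.

\begin{lemma}
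Sums and products of positive definite functions are positive definite, and so are their compositions with homomorphisms. If $g$ is even and $|g|\leqslant 1/|G|$, then $\delta+g$ is positive definite. If $\kappa$ is positive definite, then there is a map $\Phi:G\to{\bf R}^{|G|}$ with
$$\|\Phi(x)-\Phi(x')\|^2=\kappa(0)-\kappa(x-x').$$
\end{lemma}
\begin{proof}
For products this is Schur's theorem. The matrix $(g(x-x'))$ has operator norm at most 1. For the last claim take vectors with Gram matrix $(\kappa(x-x')/2)$.
\end{proof}

The next lemma is an application of the method of Kleitman and Winston \cite{KW}.

\begin{lemma}
Let the vertex set $X$ of a graph be divided into classes of size $L$. Suppose every $A\subset X$ of density at least $\mu$ contains a vertex with at least $\Delta$ neighbors in $A$, where $\Delta>3L\mu^{-1}\ln(|X|+1)$. Then there is a set $X'$, with one vertex from each class, whose independent subsets have at most $3\mu|X'|$ elements.
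\end{lemma}
\begin{proof}
Order $X$, and let $I$ be an independent set. Start with $A=X$. While $|A|\geqslant\mu|X|$, remove the first vertex of $A$ that has at least $\Delta$ neighbors in $A$. If it belongs to $I$, record it and remove its neighbors too. At most $|X|/\Delta$ vertices are recorded. They determine the final set $A$, which contains the rest of $I$. So there are at most $(|X|+1)^{|X|/\Delta}<e^{\mu|X|/(3L)}$ possible final sets.

Pick one vertex from each class, uniformly and independently. By Chernoff's inequality, a given final set contains more than $2\mu|X|/L$ of them with probability at most $e^{-\mu|X|/(3L)}$. Hence for some $X'$ this happens for no final set. Since $|X|/\Delta\leqslant\mu|X'|$, the lemma follows.
\end{proof}

\begin{lemma}
There are constants $C$ and $0<c_1<1$, and an increasing sequence of integers $n$ with bounded consecutive ratios, such that for each of these $n$ the following holds. There are an abelian group $X$ of order at most $e^{Cn}$, a subgroup $X_0$, and a map $\Phi$ from $X$ to a Euclidean space of dimension at most $Cn$, for which

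\noindent $(i)$ $\|\Phi(x)-\Phi(x')\|\geqslant 1$ whenever $x-x'\notin X_0$;

\noindent $(ii)$ every $A\subset X$ of density at least $e^{-c_1n}$ contains a point $x$ such that at least $e^n|X_0|$ points $x'\in A$ satisfy $x-x'\notin X_0$ and $\|\Phi(x)-\Phi(x')\|=1$.
\end{lemma}

Lemma 3 is proved in Section 3.

\medskip

\noindent{\bf Theorem.} {\it There is $c>1$ such that for all large $d$ there is a nonempty finite packing of equal balls in ${\bf R}^d$ in which every subfamily of pairwise nontouching balls has density at most $c^{-d}$. In particular,}
$$c^d\leqslant\chi(d)\leqslant k(d)+1.$$

\begin{proof}
Take the largest $n$ in Lemma 3 with $Cn\leqslant d$. Then $n/d$ is bounded away from zero. Join $x$ and $x'$ if $x-x'\notin X_0$ and $\|\Phi(x)-\Phi(x')\|=1$. For large $n$, Lemma 2 applies to the cosets of $X_0$ with $\mu=e^{-c_1n}$ and $\Delta=e^n|X_0|$. By $(i)$, the balls of diameter 1 with centers in $\Phi(X')$ form a packing. Its kissing graph is the graph induced on $X'$, and its independent sets have density at most $3e^{-c_1n}$.
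\end{proof}

\section{Proof of Lemma 3.}

We need a way to measure excess weight by a sum of bounded local terms. The next lemma provides one; it is proved in Section 4. It is important that $B$ does not depend on $R$.

\begin{lemma}
There are an integer $K$ and a number $0<\varepsilon<1/10$ such that for every large prime $p$ there is an integer $B$ with the following property. For every integer $R\geqslant2$ there is an increasing sequence of multiples $n$ of $R$, with consecutive ratios tending to $1$, such that for each of these $n$ and each integer $0\leqslant D\leqslant n$ there exist
\begin{itemize}
\item $\F_p$-spaces $Y,Z$ of size at most $B^n$, and a linear surjection $a:Y\to\F_p^n$;
\item a set $\Omega$ of $Kn$ {\em tests}, and for each $P\in\Omega$ linear maps $y\mapsto y_P$ and $z\mapsto z_P$ from $Y$ and $Z$ to spaces $Y_P$ and $Z_P$ of size at most $B$;
\item even integer-valued functions $b_P$ on $Y_P\times Z_P$, with $b_P(0,0)=0$ and $|b_P|\leqslant B$.
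\end{itemize}
With $b(y,z):=\sum_Pb_P(y_P,z_P)$ they satisfy the following.

\noindent $(a)$ If $U\subset\Omega$ and $|U|\leqslant n$, then $\ker a$ maps onto $\prod_{P\in U}Y_P$.

\noindent $(b)$ For all $y,z$ we have $b(y,z)\leqslant R\max\{0,|a(y)|-D\}$.

\noindent $(c)$ Let $U\subset\Omega$, $|U|\leqslant\varepsilon n$, and $A\subset Z$. All but at most $4^{-Kn}|Z|$ points $x\in A$ have this property: for every $y$ with $D\leqslant|a(y)|\leqslant D+n/(2R)$ there is $z$ such that
$$x+z\in A,\qquad z_P=0\ \mbox{ for }P\in U,\qquad b(y,z)=R\,(|a(y)|-D).$$
\end{lemma}

\begin{proof}[Proof of Lemma 3]
{\bf 1.} Put $\beta=\varepsilon/(2K)$. Fix a prime $p>\max\{2^{22},1/\beta\}$ to which Lemma 4 applies, and let
$$J=1000pK,\qquad\eta=\frac1{2pB^3},\qquad R=\frac{5J}{\eta},\qquad\alpha=\frac1{10R}.$$
Next fix a multiple $r$ of 4 that is large in terms of all these constants, and put
$$Q=p^r,\qquad T=Q^{1/4}.$$
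By $\Tr$ we denote the trace from $\F_Q$ to $\F_p$.

Garcia and Stichtenoth \cite{GS} proved that for every $j\geqslant1$ there is a curve over $\F_Q$ of genus $g\leqslant Q^{j/2}$ with at least $(\sqrt Q-1)Q^{j/2}$ rational points. For each large $j$ choose $n$ from Lemma 4 between $TQ^{j/2}/4$ and $TQ^{j/2}/2$. These $n$ have bounded consecutive ratios. The curve has more than $nT$ rational points, and $2g\leqslant8n/T\leqslant\alpha n/2$. We apply Lemma 4 with
$$D=\lfloor(1-\beta-3\alpha)n\rfloor.$$

Call $Kn/J$ of the indices $1,\ldots,n$ {\em switches}, and the others {\em blocks}. Divide $\Omega$ into sets $\Omega(i)$ of size $J$, one for each switch $i$.

\medskip

{\bf 2.} Now we choose a code. Assign $T$ rational points of the curve to each block and one to each switch, all distinct. These are the {\em coordinates}. Let $P_\infty$ be another rational point. Let ${\cal C}^\perp$ consist of the value vectors of the functions in the Riemann--Roch space $L((D+2g-2)P_\infty)$, and let ${\cal C}$ be the dual code. By the Riemann--Roch theorem (see \cite[Chap.~2]{Sti}), every nonzero $u\in{\cal C}$ has $|u|\geqslant D$, and at most $Q^{D+\alpha n/2-l}$ nonzero words of ${\cal C}^\perp$ vanish at $l$ given coordinates.

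Give each block coordinate a multiplier $\theta\in\F_Q^*$, and each switch coordinate the multiplier 0. A {\em selection} is a choice of one coordinate for each index $i$. Given a selection, we write $\zeta_i$ and $\theta_i$ for the entry of a word $\zeta$ and the multiplier at the chosen coordinate. Put $k=\lceil D+\alpha n\rceil$. The selection is {\em good} if no nonzero $\zeta\in{\cal C}^\perp$ satisfies $\zeta_i\in\F_p\theta_i$ for $k$ indices $i$.

Choose the multipliers at random. For a fixed selection there are at most $3^n$ ways to choose the $k$ indices and the $l$ among them at which $\zeta_i=0$. For each way, the expected number of offending words is at most
$$Q^{D+\alpha n/2-l}(p/Q)^{k-l}\leqslant p^nQ^{-\alpha n/2}.$$
Since $r$ is large, $(3p)^nQ^{-\alpha n/2}\leqslant1/2$. So we can fix multipliers for which at least half of all selections are good.

\medskip

{\bf 3.} Next we construct an alphabet for the switches. Let $W=\F_Q\times\F_Q$ and $m=40r$. There are $\F_p$-linear forms $\ell_1,\ldots,\ell_m$ on $W$ such that at most $m/10$ of them vanish at any $w\neq0$, and the squares of their restrictions to $0\times\F_Q$ are linearly independent.

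Indeed, choose them one at a time, uniformly among the forms that preserve the second property. As $m<r(r+1)/2$, the excluded forms satisfy a nontrivial quadratic equation, so they make up at most half of all forms. Hence the next form vanishes at a given $w\ne0$ with conditional probability at most $2/p$. The first property fails with probability at most $p^{2r}2^m(2/p)^{m/10}=(2^{44}/p^2)^r<1$.

Let $e_x$, $x\in\F_p$, be the standard basis of $\F_p^p$. For $w=(w_1,w_2)\in W$ put
$$s(w)=(1,\,w_1,\,e_{\ell_1(w)},\ldots,e_{\ell_m(w)})\in\F_p\times\F_Q\times(\F_p^p)^m.$$
Let $V$ be the $\F_p$-span of these vectors. For $v=(a,u,v^1,\ldots,v^m)\in V$ put
$$\varphi(v)=\frac1m\sum_{j=1}^m2^{-|v^j|}.$$
Each term is a product of functions $(1+\delta)/2$, so $\varphi$ is positive definite. We have $0<\varphi\leqslant\varphi(0)=1$, and $\varphi=1/2$ on the nonzero multiples of the vectors $s(w)$. Moreover,
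\begin{equation}\label{phi}
\varphi(v)\leqslant1/2\ \mbox{ if }a\ne0,\qquad\varphi(v)\leqslant1/3\ \mbox{ if }a=0,\ u\neq0.
\end{equation}
To see this, write $v=\sum\lambda_ws(w)$ and put $\bar w=\sum\lambda_ww$. The entries $v^j_x$ of $v^j$ satisfy $\sum_xv^j_x=a$ and $\sum_xxv^j_x=\ell_j(\bar w)$. If $a\neq0$, then all $v^j\ne0$. If $a=0$ and $u\neq0$, then $\bar w\neq0$, so $|v^j|\geqslant2$ for at least $9m/10$ indices $j$. This gives $\varphi\leqslant1/10+9/40<1/3$.

Call a linear form on $V$ {\em plain} if it depends only on $(a,u)$. We claim:
\begin{equation}\label{plain}
\mbox{if $\xi$ is not plain, then $\xi(s(w_1,w_2))$ is nonconstant in $w_2$ for every $w_1$.}
\end{equation}
Indeed, $\xi(s(w))$ is an affine function plus $\sum_jf_j(\ell_j(w))$, where the $f_j$ are polynomials of degree less than $p$. If all $f_j$ are affine, then $\xi(s(w))$ is affine, and it is independent of $w_2$ only when $\xi$ is plain. Otherwise let $l\geqslant2$ be the largest degree. The $l$-th powers of the restricted forms are linearly independent: differentiating a relation $l-2$ times in an arbitrary direction gives a relation between the squares. So $\xi(s(w))$ is a polynomial in $w_2$ of degree exactly $l<p$, and it is not a constant function.

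\medskip

{\bf 4.} Let $X_1$ be the $\F_p$-space of triples $(u,v,y)$ of the following kind. The word $u$ belongs to ${\cal C}$. For each switch $i$ there is an element $v_i=(a_i,u_i,\ldots)\in V$, where $u_i$ is the entry of $u$ at this switch. For each block $i$ define $a_i=\sum\Tr(\theta_ju_j)$, summed over the $T$ coordinates $j$ of the block. Finally, $y\in Y$ satisfies $a(y)=(a_1,\ldots,a_n)$.

Put $X=X_1\times Z$, and let $X_0$ be the subspace $u=0$. Then $\log|X|=O(n)$ and
\begin{equation}\label{labels}
|X_0|\leqslant B^{2n}p^{(1+40pr)Kn/J}\leqslant B^{2n}Q^{n/20}.
\end{equation}
For each switch $i$ define a function on $X$ by
$$\kappa_i=\varphi(v_i)\cdot\frac1J\sum_{P\in\Omega(i)}\bigl(3+\delta(a_i,y_P,z_P)+\eta\,b_P(y_P,z_P)\bigr).$$
By Lemma 1 it is positive definite, and $\kappa_i(0)=4$. Let
$$F=\frac52\sum_j(1-\delta(u_j))+\sum_i(4-\kappa_i),$$
where $j$ runs over the block coordinates and $i$ over the switches. There are $O(n)$ terms, and each factors through a group of order bounded independently of $n$. By Lemma 1 there is a map $\Phi$ to a space of dimension $O(n)$ with
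$$\|\Phi(x)-\Phi(x')\|^2=\frac2{5D}\,F(x-x').$$

\medskip

{\bf 5.} Now we prove $(i)$. Put $\gamma_i=(\eta/J)\sum_{P\in\Omega(i)}b_P$, so that $|\gamma_i|\leqslant1$.

If $a_i\neq0$, then $\kappa_i\leqslant(3+\gamma_i)/2$ by (\ref{phi}). If $a_i=0$ and $u_i\neq0$, then $\kappa_i\leqslant(4+\gamma_i)/3\leqslant(3+\gamma_i)/2$. In every case $\delta+\eta b_P\leqslant1+\eta b_P/2$, because $b_P(0,0)=0$; hence $\kappa_i\leqslant4+\gamma_i/2$. Together these give
\begin{equation}\label{switch}
4-\kappa_i\geqslant\frac52\,(1-\delta(a_i,u_i))-\frac{\gamma_i}2.
\end{equation}
Equality holds if $v_i$ is a nonzero multiple of some $s(w)$. It also holds if $v_i=0$ and $(y_P,z_P)=0$ for all $P\in\Omega(i)$.

A block with $a_i\neq0$ contains a nonzero entry of $u$. Therefore, summing (\ref{switch}) and using $\eta/(2J)=5/(2R)$, we get
$$F\geqslant\frac52\left(\max\{|u|,|a(y)|\}-\frac{b(y,z)}R\right).$$
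If $u\neq0$, then $|u|\geqslant D$, and $(b)$ yields $F\geqslant5D/2$. This is $(i)$.

\medskip

{\bf 6.} We turn to $(ii)$. Fix a good selection, and let $X_2\subset X_1$ be the subspace where $u$ is supported on the chosen coordinates. We construct a measure on $X_2$.

For a block $i$ put $V_i=\F_Q$ and $v_i=u_i$, so that $a_i=\Tr(\theta_iv_i)$. Let $\pi_i$ be the uniform distribution on $\{a_i\ne0\}$. For a switch put $V_i=V$, and let $\pi_i$ be the distribution of $\lambda s(w)$ with $\lambda\in\F_p^*$ and $w\in W$ uniform. For a linear form $\xi$ on $V_i$ let $\widehat\pi_i(\xi)$ be the mean of $\exp(2\pi\sqrt{-1}\,\xi/p)$. We use three facts.
\begin{itemize}
\item Since $\pi_i$ is invariant under $\F_p^*$, the number $\widehat\pi_i(\xi)$ is real and at least $-1/(p-1)$.
\item If $\xi$ is plain (for a block, all forms are called plain), then $\widehat\pi_i(\xi)=0$ unless $\xi$ is a multiple of $a_i$. For a nonzero multiple it is $-1/(p-1)$.
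\item By (\ref{plain}), if $\xi$ is not plain, then the conditional mean given $(a_i,u_i)$ has modulus at most $\rho$. Here $\rho<1$ does not depend on $n$, and we take $\rho\geqslant1/(p-1)$.
\end{itemize}

For $S\subset\{1,\ldots,n\}$ with $|S|\geqslant k$, choose $v_i$ independently from $\pi_i$ for $i\in S$, and put $v_i=0$ otherwise. Let $\nu_S$ be this distribution conditioned on $u\in{\cal C}$. Identify $\zeta_i$ with the form $\Tr(\zeta_iu_i)$. The indicator of ${\cal C}$ is the average of the characters given by the words of ${\cal C}^\perp$, so
\begin{equation}\label{dual}
\widehat\nu_S(\xi)=\sum_{\zeta\in{\cal C}^\perp}\ \prod_{i\in S}\widehat\pi_i(\xi_i+\zeta_i).
\end{equation}
To check the normalization, take $\xi=0$. As the selection is good, only $\zeta=0$ contributes. Thus the event $u\in{\cal C}$ has probability exactly $1/|{\cal C}^\perp|$.

Now let $S$ contain each index independently with probability $1-\beta$. Let $U(S)$ be the union of the $\Omega(i)$ over the switches $i\notin S$. Call $S$ {\em admissible} if
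$$D+2\alpha n\leqslant|S|\leqslant D+5\alpha n,\qquad|U(S)|\leqslant\varepsilon n.$$
The means of $|S|$ and $|U(S)|$ are $D+3\alpha n+O(1)$ and $\varepsilon n/2$. So the probability that $S$ is not admissible is exponentially small in $n$.

For admissible $S$ draw $(u,v)$ from $\nu_S$. Then draw $y$ uniformly subject to $a(y)=(a_i)$ and $y_P=0$ on $U(S)$; this is possible by $(a)$. The sum of these distributions, with weights $\Prob(S)$, is a symmetric measure $\nu$ on $X_2$ of mass at least $1/2$.

\medskip

{\bf 7.} We prove that for some $c_2>0$ and all large $n$,
\begin{equation}\label{pos}
\mbox{every Fourier coefficient of $\nu$ is at least }-e^{-c_2n}.
\end{equation}
Write a linear form on $X_2$ as $\sum_i\xi_i(v_i)+\omega(y)$. If the restriction of $\omega$ to $\ker a$ is not a sum of forms $\omega_P(y_P)$ over at most $n/2$ tests, then the coefficient is zero. Otherwise this representation is unique by $(a)$. In that case $\omega-\sum\omega_P$ is a form in $a(y)$, which we absorb into the $\xi_i$. The mean over $y$ is then 1 if $U(S)$ contains all $P$ with $\omega_P\neq0$, and 0 otherwise. So there is a set $I_0$ of switches such that, by (\ref{dual}), the coefficient equals
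\begin{equation}\label{sum}
\sum_{S}\ \sum_{\zeta\in{\cal C}^\perp}\Prob(S)\prod_{i\in S}\widehat\pi_i(\xi_i+\zeta_i),
\end{equation}
where $S$ runs over the admissible sets disjoint from $I_0$.

Let $N$ be the set of $i$ for which $\xi_i$ is not plain. Conditioning on all $(a_i,u_i)$ gives $|\widehat\nu_S(\xi)|\leqslant\rho^{|S\cap N|}$. If $|N|\geqslant\alpha n/2$, then (\ref{sum}) has modulus at most $(\beta+(1-\beta)\rho)^{\alpha n/2}$, and we are done.

Suppose $|N|<\alpha n/2$. If $|S\setminus N|\geqslant k$, then at most one $\zeta$ gives a nonzero product for this $S$. Indeed, for two such words, $\zeta_i-\zeta_i'$ is a multiple of $a_i$ at every $i\in S\setminus N$, and the selection is good. This applies to all admissible $S$.

Put $O_\zeta=\{i:\xi_i+\zeta_i=0\}$; this set is disjoint from $N$. Let $\Sigma$ be the sum (\ref{sum}) with the condition ``$S$ is admissible'' replaced by $|S\cap O_\zeta|\geqslant k$. Fix $\zeta$ and $S\cap O_\zeta$, and sum over the rest of $S$. We get a nonnegative multiple of
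$$\prod_{i\notin O_\zeta\cup I_0}\bigl(\beta+(1-\beta)\widehat\pi_i(\xi_i+\zeta_i)\bigr).$$
Every factor is nonnegative, since $\beta>1/p$. Therefore $\Sigma\geqslant0$.

It remains to compare the two sums. In either sum each $S$ gives at most one nonzero term. A term of (\ref{sum}) missing from $\Sigma$ has at least $\alpha n$ factors of modulus at most $\rho$, so these terms have total modulus at most $\rho^{\alpha n}$. A term of $\Sigma$ missing from (\ref{sum}) has modulus at most $\Prob(S)$ with $S$ not admissible. This proves (\ref{pos}).

\medskip

{\bf 8.} Now we use Delsarte's inequality \cite{Del}. If $A\subset X_2$ has density $\mu$, then by (\ref{pos}) and Parseval's identity
$$\frac1{|X_2|}\sum_{x,x'\in A}\nu(x-x')=\sum_\xi|\widehat{{\bf 1}_A}(\xi)|^2\,\widehat\nu(\xi)\geqslant\frac{\mu^2}2-\mu e^{-c_2n}.$$
So if $\mu>2e^{-c_2n}$, then two points of $A$ have their difference in the support of $\nu$.

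Let $A\subset X=X_1\times Z$ have density at least $\mu_0:=3e^{-c_2n}+2^{-Kn}$. Apply $(c)$ to the fiber of $A$ over each point of $X_1$, for every $U$ with $|U|\leqslant\varepsilon n$, and delete all exceptional points. We lose at most $2^{Kn}4^{-Kn}|X|$ points. What remains has density greater than $2e^{-c_2n}$ in some coset of $X_2\times0$. So it contains points $x,x'$ with $x-x'=(u,v,y,0)$, where $(u,v,y)$ comes from an admissible set $S$.

Here $|a(y)|=|S|$ lies between $D$ and $D+n/(2R)$. By $(c)$ with $U=U(S)$ we can change the $Z$-component of $x$, staying in $A$, so that
$$x-x'=(u,v,y,z),\qquad z_P=0\ \mbox{ on }U(S),\qquad b(y,z)=R\,(|S|-D).$$
Then equality holds in (\ref{switch}) for every switch. Each block in $S$ has exactly one nonzero entry of $u$, and the other blocks have none. Thus
$$F(x-x')=\frac52\left(|S|-\frac{b(y,z)}R\right)=\frac52D,$$
i.e. $\|\Phi(x)-\Phi(x')\|=1$. Note that $u$ is supported on our selection and is nonzero in at least $n/2$ blocks.

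\medskip

{\bf 9.} Finally, let $A$ have density at least $2\mu_0$. Repeating {\bf 8}, we find at least $|A|/4$ disjoint pairs of this kind for each good selection. One pair can arise from at most a fraction $T^{-n/2}$ of all selections, and at least half of the selections are good. So $A$ contains at least $|A|T^{n/2}/8$ such pairs, and some point belongs to at least
$$T^{n/2}/4=Q^{n/8}/4$$
of them. Since $B$ does not depend on $r$, and $r$ is large, (\ref{labels}) shows that this exceeds $e^n|X_0|$. Thus $(ii)$ holds for any positive $c_1<\min\{c_2,1/2\}$ and all large $n$.
\end{proof}

\noindent{\bf Remark.} The Theorem also holds for binary codes. Up to an added positive constant, the matrix of $3+\delta+\eta b_P$ is nonnegative and diagonally dominant. Hence it is a nonnegative rational combination of matrices ${\bf 1}_E(x){\bf 1}_E(x')$. The same is true for $\delta$, and this property is preserved by sums and products. Clearing the bounded denominators, we realize a multiple of $F$ as a Hamming distance in $\{0,1\}^{O(n)}$. So there are binary codes in which every subcode of larger minimum distance is exponentially smaller.

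\section{Proof of Lemma 4.}

Apart from the notation of Lemma 4, letters are used afresh in this section. We need three known facts. Let $p\geqslant5$ and $\ell>p$ be primes, $q=p^2$, $\Gamma={\rm PSL}_2(\F_\ell)$ and $n=|\Gamma|$.

\smallskip

\noindent{\it Curves} (Igusa \cite{Igu}, Ihara \cite{Iha}). There is a smooth, projective, geometrically irreducible curve over $\F_q$ of genus $g\leqslant n$ whose function field ${\cal K}$ is a Galois extension of $\F_q(t)$ with group $\Gamma$, and for which at least $\lfloor p/12\rfloor$ values of $t$ in $\F_q$ have fibers consisting of $n$ rational points. (This is the modular curve of full level $\ell$, in the form where Frobenius acts on the level structure as $-p$. The function $t$ is the $j$-invariant, and the values are the supersingular ones other than $0$ and $1728$.)

\smallskip

\noindent{\it Expansion} (a consequence of Selberg's theorem, see \cite[\S4.4]{Lub}). There are an absolute constant $0<h\leqslant1$ and generators $\sigma_1,\sigma_2$ of $\Gamma$ such that in their 4-regular Cayley graph at least $h|T|$ edges leave any set $T$ with $|T|\leqslant n/2$. Put $M=\lceil2/h\rceil$.

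\smallskip

\noindent{\it Flows} (the max-flow min-cut theorem). Let integer net outflows be prescribed on a set $I$ of vertices of a graph. Suppose that for each $T\subset I$ their sum over $T$ has modulus at most $M$ times the number of edges leaving $T$. Then they are realized by an integer flow of modulus at most $M$ on each edge.

\smallskip

Let $\Omega_1,\ldots,\Omega_K$ be fibers as above, over $t_1,\ldots,t_K$, and let $\Omega$ be their union. Let $H$ be the polar divisor of $t$. It is $\Gamma$-invariant and has degree $n$. Put $L_m=L(mH)$. A nonzero function in $L_m$ has at most $mn$ zeros on $\Omega$. By the Riemann--Roch theorem, functions in $L_3$ take arbitrary values at any $n$ points of $\Omega$, and functions in $L_4$ at any $2n$ points.

For $f\in{\cal K}$ we write $f\equiv0$ if $f$ is regular and vanishes at every point of $\Omega_1$. Fix a nonsquare $\nu\in\F_q$, and put
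$$\pi=(t-t_1)(t-t_2),\qquad c_f=\nu(t-t_2)^2f^2+\pi,$$
$$\Psi_f(x)=x_1^2-\nu x_2^2-\pi\,(x_3^2-c_fx_4^2).$$

\begin{lemma}
If $\Psi_f$ has a nontrivial zero in ${\cal K}^4$, then $f\equiv0$. Conversely, if $f\in L_{11}$ and $f\equiv0$, then $\Psi_f$ has two zeros $x,x'\in L_{87}^4$ that do not both vanish at any point of $\Omega$.
\end{lemma}

A proof is given in the Appendix. Expressing integrality by quadratic forms is an idea of J.~Robinson, developed for global fields by Rumely \cite{Rum}. Checking a computation by identities on a curve with many automorphisms is an idea from probabilistically checkable proofs \cite{BKKM}, and Rubinstein \cite{Rub} used algebraic geometry codes to turn such checks into distances.

\begin{proof}[Proof of Lemma 4]
{\bf 1.} Put $\varepsilon=h/280$. The absolute constant $K$ is chosen in {\bf 4}, and $p$ is large in terms of $K$ and $M$. Given $R$, let $\ell$ run over the large primes with $2R\mid\ell-1$. Then $\Gamma$ has an element $\tau$ of order $R$, and $R\mid n$. Consecutive ratios of $n$ tend to 1 by the prime number theorem for progressions.

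Write $f^\sigma(P)=f(\sigma P)$. The edges from $P$ to $\sigma_1P$ and $\sigma_2P$ make $\Omega_1$ a copy of the Cayley graph. A flow is a pair $\phi=(\phi_1,\phi_2)$, where $\phi_j(\sigma_jP)$ is the amount sent from $P$ to $\sigma_jP$. Its net outflow is
$$\dv\phi=\phi_1^{\sigma_1}-\phi_1+\phi_2^{\sigma_2}-\phi_2,$$
and this has sum zero over $\Omega_1$.

Let $Y$ consist of the $y\in L_4$ whose values on $\Omega_1$ lie in $\F_p$, and let $a(y)$ be the vector of these values. Put $y_P=y(P)\in Y_P=\F_q$ for $P\notin\Omega_1$, and $Y_P=0$ for $P\in\Omega_1$. Interpolation gives the surjectivity of $a$, and $(a)$.

An element $z\in Z$ consists of the following arrays, with entries in $L_{91}$:
\begin{itemize}
\item two {\em selectors} $s',s''$, which are $S_1\times S$ matrices;
\item two {\em messages} $e',e''$, which are columns of length $S$;
\item an $S_2\times(1+k)$ matrix $\Lambda$.
\end{itemize}
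The constants $S,S_1,k,S_2$ will be chosen in this order, and they depend only on $p$. Let $z_P$ be the list of the values of all entries at $P,\sigma_1P,\sigma_2P,\tau P$.

The {\em reading} of a selector $s$ and a message $e$ at $P\in\Omega_1$ is $e_j(P)$ if the $j$-th column is the only nonzero column of $s(P)$. In all other cases it is 0. Put $\gamma(P)=1$ if the reading of $(s',e')$ is nonzero, and $\gamma(P)=0$ otherwise, including all $P\notin\Omega_1$. Fix an even map from $\F_q$ onto $\{-M,\ldots,M\}^2$ that sends 0 to $(0,0)$. Applied to the readings of $(s'',e'')$, it defines an integer flow $\phi$.

\medskip

{\bf 2.} We now express the inequality $\sum\gamma\leqslant R(|a(y)|-D)$ by equations. Fix $\rho_0,\rho_1\in L_3$ whose restrictions to $\Omega_1$ are the indicators of a set of $D$ points and of a set of representatives of the $\tau$-orbits, respectively.

Introduce unknown functions $y^*,w_1,w_2,w_3$, and two flows $\psi,\psi'$, each component of which is a sum of $2M$ further unknowns. Consider the conditions
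$$w^2-w\equiv0\quad\mbox{for each of these unknowns $w$ except }y^*,$$
$$(t-t_1)y^*\equiv0,\qquad w_1-y^2y^*\equiv0,\qquad w_2^\tau-w_2\equiv0,$$
$$w_1-\rho_0-\rho_1w_2-\dv\psi\equiv0,\qquad w_2-w_3-\dv\psi'\equiv0,$$
$$(1-w_3)(s'e')_j\equiv0\qquad(1\leqslant j\leqslant S_1).$$
For each condition $f\equiv0$ introduce eight more unknowns $x,x'$, and replace the condition by
\begin{equation}\label{cert}
\Psi_f(x)=\Psi_f(x')=0,\qquad(x,x')\neq0.
\end{equation}
Let $k$ be the total number of unknowns. It depends only on $M$ and $S_1$. A solution $\omega\in{\cal K}^k$ of the system (\ref{cert}) is a {\em certificate} for $(y,s',e')$.

Suppose a certificate exists. By Lemma 5 all the conditions hold. So $y^*$ is regular on $\Omega_1$, and the unknowns in the first line are regular there with values 0 and 1. As $p>4M+2$, the two flow conditions hold in integers. Summing over $\Omega_1$ we get
$$\sum w_3=\sum w_2=R\sum\rho_1w_2=R\Bigl(\sum w_1-D\Bigr).$$
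Also, $w_1=1$ only where $y\neq0$, and $\gamma\leqslant w_3$. Therefore,
\begin{equation}\label{sound}
\sum\gamma\leqslant R\,(|a(y)|-D).
\end{equation}

Conversely, suppose $s',e'$ have entries in $L_4$, and $s'e'$ vanishes on $\Omega_1\setminus W$, where $W\subset\Omega_1$ has $R(|a(y)|-D)$ points. On $\Omega_1$ let $w_1$ be the indicator of $y\neq0$, let $w_2$ be that of a union of $|a(y)|-D$ orbits of $\tau$, and let $w_3$ be that of $W$. Put $y^*=y^{-2}$ where $y\ne0$. The required outflows have sum zero and modulus at most 2, so the flows exist by expansion. Adding $M$ to their components does not change the outflows, and makes each component a sum of $2M$ bits.

Extend all these values to functions in $L_3$. Then every $f$ lies in $L_{11}$. By Lemma 5 there is a certificate $\omega\in L_{87}^k$ in which no pair $(x,x')$ vanishes at a point of $\Omega$. We call such a certificate {\em proper}.

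\medskip

{\bf 3.} Now we define the tests. A test $P\in\Omega_1$ {\em passes} if $\Lambda(P)\neq0$ or $\gamma(P)=\dv\phi(P)$. A test $P\notin\Omega_1$ passes if both of the following hold.
\begin{itemize}
\item Each of $\Lambda(P),\Lambda(\sigma_1P),\Lambda(\sigma_2P),\Lambda(\tau P)$ is either zero or a nonzero column times a row $(1,v)$, $v\in\F_q^k$.
\item If none of the four is zero, then the system (\ref{cert}), with its coefficients evaluated at $P$, holds when the four rows $v$ are substituted for the unknowns and their translates.
\end{itemize}
Put $b_P=\gamma(P)$ if the test passes, and $b_P=\gamma(P)-(4M+1)$ if it fails.

Clearly $b_P$ depends only on $(y_P,z_P)$, and $b_P(0,0)=0$. Changing the sign of $(y,z)$ does not change $\gamma$, $\phi$, the rows $v$, $y^2$ or $s'e'$, so $b_P$ is even. The size bounds in the lemma hold with a $B$ that depends only on $p$.

\medskip

{\bf 4.} Let us prove $(b)$. If at least $n$ tests fail, then $b\leqslant0$. If $\Lambda=0$, then $\sum\gamma=\sum_{\Omega_1}(\gamma-\dv\phi)$, and only failed tests contribute to the last sum, at most $4M+1$ each. So again $b\leqslant0$.

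Suppose $\Lambda\neq0$ and fewer than $n$ tests fail. Then more than $(K-2)n$ tests outside $\Omega_1$ pass. For $K\geqslant93$ we have $\Lambda(P)\neq0$ at one of them. Hence some row of $\Lambda$ has the form $e\cdot(1,\omega)$ with $0\neq e\in L_{91}$ and $\omega\in{\cal K}^k$.

The equations (\ref{cert}) have degree at most 6 in the unknowns and their translates. Substitute $\omega$ and multiply by $(e\,e^{\sigma_1}e^{\sigma_2}e^\tau)^6$. We obtain functions in $L_m$, where $m$ is an absolute constant; it does not depend on the number of unknowns or the sizes of the arrays. Put $K=m+400$.

The four translates of $e$ have at most $364n$ zeros on $\Omega$. So the values of $\omega$ and its translates satisfy (\ref{cert}) at more than $mn$ points. Therefore the equations hold identically, and no pair $(x,x')$ is zero. Thus $\omega$ is a certificate, and (\ref{sound}) gives $(b)$.

\medskip

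{\bf 5.} For $(c)$ we need a version of the Sauer--Shelah lemma (cf.\ \cite{KM}). Let ${\cal B}\subset\F_q^I$, and let $I'$ contain each element of $I$ independently with probability $1/q$. Then
\begin{equation}\label{shatter}
\mbox{density of }{\cal B}\leqslant\Prob({\cal B}\mbox{ projects onto }\F_q^{I'}).
\end{equation}
This is clear if $I$ is empty. Otherwise slice ${\cal B}$ by the last coordinate. For a set $I''$ of the other coordinates let $\mu(I'')$ be the fraction of slices that project onto $\F_q^{I''}$. By induction the density is at most the mean of $\mu$. If $\mu>0$, then ${\cal B}$ projects onto $\F_q^{I''}$, and if $\mu=1$, then the last coordinate can be added to $I''$. Now (\ref{shatter}) follows from $\mu\leqslant(1-1/q){\bf 1}_{\mu>0}+(1/q){\bf 1}_{\mu=1}$.

Fix $U$ as in $(c)$. Let $\bar U=U\cup\sigma_1U\cup\sigma_2U\cup\tau U$ and $\Omega'=\Omega_1\setminus\bar U$. Let $E$ be the space of functions in $L_4$ that vanish on $\bar U$. They take arbitrary values on $\Omega'$.

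A {\em pointer} is a map $\lambda:\Omega'\to\{0,1,\ldots,S\}$ with at most $\varepsilon n$ zeros. A set of columns $e\in E^S$ {\em controls} $\lambda$ if the vector $(e_{\lambda(P)}(P))_{\lambda(P)\neq0}$ takes all possible values on this set. Apply (\ref{shatter}) with $I=\Omega'\times\{1,\ldots,S\}$. The probability that $I'$ misses all $S$ coordinates at more than $\varepsilon n$ points is at most
$$\theta:=2^n(1-1/q)^{S\varepsilon n}.$$
So every subset of $E^S$ of density greater than $\theta$ controls some pointer.

\medskip

{\bf 6.} Consider the following subspaces of $Z$. In each of them the arrays not mentioned are zero.
\begin{itemize}
\item $V'$ is given by $e'\in E^S$, and $V''$ by $e''\in E^S$.
\item $V(\omega)$, for $\omega\in L_{87}^k$, is given by $\L=e\cdot(1,\omega)$ with $e\in E^{S_2}$.
\item $V(\lambda',\lambda'')$, for two pointers, consists of the selectors $s',s''$ with entries in $E$ such that at each $P\in\Omega'$ only column $\lambda'(P)$ of $s'(P)$ and column $\lambda''(P)$ of $s''(P)$ may be nonzero. The pointer value 0 allows no column.
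\end{itemize}
Put $\theta_1=4^nq^{-S_1\varepsilon n}$ and $\theta_2=2^nq^{-S_2\varepsilon n}$. For all but a fraction $\theta_1$ of $V(\lambda',\lambda'')$, at most $\varepsilon n$ of the allowed columns vanish. For all but a fraction $\theta_2$ of $V(\omega)$, the matrix $\Lambda$ vanishes at no more than $\varepsilon n$ points of $\Omega'$.

Suppose a subset of $Z$ is colored with $N$ colors. Call a point $x$ of it {\em $\mu$-poor in $V$} if the points of its color have density at most $\mu$ in $x+V$. There are at most $N\mu|Z|$ such points, even if the subspace $V$ depends on the color. We define $A\supset A_4\supset A_3\supset A_2\supset A_1$ as follows.
\begin{itemize}
\item Give $A$ a single color, and delete the points that are $\theta$-poor in $V''$. This leaves $A_4$. For $x\in A_4$ choose a pointer $\lambda''(x)$ controlled by $(A-x)\cap V''$.
\item Color $A_4$ by $\lambda''$, and delete the points that are $\theta_2$-poor in some $V(\omega)$. This leaves $A_3$.
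\item Color $A_3$ by $\lambda''$, and delete the points that are $\theta$-poor in $V'$. This leaves $A_2$. For $x\in A_2$ choose a pointer $\lambda'(x)$ controlled by the set of $v\in V'$ such that $x+v$ is in $A_3$ and has the color of $x$.
\item Color $A_2$ by $(\lambda',\lambda'')$, and delete the points that are $\theta_1$-poor in $V(\lambda',\lambda'')$. This leaves $A_1$.
\end{itemize}
The density of $A\setminus A_1$ in $Z$ is at most
$$2(S+1)^n\theta+(S+1)^{2n}\theta_1+(S+1)^nq^{88kn}\theta_2.$$
Choose $S$, then $S_1$ (which determines $k$), then $S_2$, so that this is at most $4^{-Kn}$. None of these choices depends on $R$ or $n$.

\medskip

{\bf 7.} Let $x\in A_1$ have pointers $\lambda',\lambda''$, and let $y$ be as in $(c)$. We build $z$ in four moves, each affecting different arrays.

First move $x$ along $V(\lambda',\lambda'')$ to a point of $A_2$ with the same pointers, in such a way that at most $\varepsilon n$ allowed columns of the displacement vanish. This fixes $s',s''$. The set $O$ of points of $\Omega_1$ at which $s'$ or $s''$ vanishes has at most $4\varepsilon n+2\varepsilon n+\varepsilon n=hn/40$ elements.

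Let $O'$ be a largest subset of $\Omega_1\setminus O$ that has at most $n/2$ points and sends at most $h|O'|/2$ edges to $G:=\Omega_1\setminus(O\cup O')$. By expansion $h|O'|\leqslant h|O'|/2+4|O|$. Hence $|O'|\leqslant n/5$ and $|G|\geqslant n/2$. By the maximality of $O'$,
\begin{equation}\label{core}
\mbox{each $T\subset G$ with $|T|\leqslant n/4$ sends at least $h|T|/2$ edges to $G\setminus T$.}
\end{equation}

Choose $W\subset G$ with $R(|a(y)|-D)\leqslant n/2$ points. The second move is along $V'$, to a point of $A_3$ with the same $\lambda''$. Since $\lambda'$ is controlled, we can make $e'_{\lambda'(P)}(P)$ equal to 1 on $W$ and to 0 at all other $P$ with $\lambda'(P)\ne0$. Then $\gamma={\bf 1}_W$, and $s'e'$ vanishes on $\Omega_1\setminus W$. By {\bf 2} there is a proper certificate $\omega$ for $(y,s',e')$.

The third move is along $V(\omega)$, to a point of $A_4$ with the same $\lambda''$. We choose it so that $\Lambda$ vanishes at no more than $5\varepsilon n\leqslant n/4$ points of $\Omega_1$. Since $\omega$ is proper, all tests outside $\Omega_1$ pass.

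Let $I$ be the set of points of $G$ where $\Lambda$ vanishes. By (\ref{core}) there is an integer flow, bounded by $M$ and supported on the edges inside $G$, whose net outflow is $\gamma(P)$ at every $P\in I$. The last move is along $V''$, to a point of $A$. Since $\lambda''$ is controlled and $s''$ has no zeros on $G$, we can choose $e''$ so that $\phi$ is this flow. Outside $G$ both $\gamma$ and $\dv\phi$ vanish. Thus all tests in $\Omega_1$ pass as well.

Let $z$ be the sum of the four displacements. Then $x+z\in A$, all entries of $z$ vanish on $\bar U$, and $b(y,z)=|W|=R(|a(y)|-D)$. This proves $(c)$.
\end{proof}

\medskip

\medskip

\noindent{\Large\bf Appendix. Proof of Lemma 5.}

\medskip

We use the Hasse--Minkowski theorem \cite[\S66]{OM}: a nondegenerate quadratic form over a global field of odd characteristic has a nontrivial zero if it has one over every completion. The bound on the size of a zero adapts the descent of Cassels \cite{Cas}.

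\begin{proof}
Suppose $f$ has order at most 0 at a point $P\in\Omega_1$. Since $\pi$ has a simple zero at $P$, the element $c_f$ is $\nu$ times a nonzero square in the completion. So both $x_1^2-\nu x_2^2$ and $x_3^2-c_fx_4^2$ vanish only trivially there, and their nonzero values have even order. As $\pi$ has odd order, $\Psi_f$ has no nontrivial zero.

Now let $f\in L_{11}$ and $f\equiv0$. In every completion, $x_1^2-\nu x_2^2$ is either split or the norm form of the unramified quadratic extension. Hence it represents every element of even order. At the points of $\Omega_1\cup\Omega_2$ both $\pi$ and $c_f$ have order 1, and we take $(x_3,x_4)=(0,1)$. At all other places $\pi$ has even order, and we take $(x_3,x_4)=(1,0)$. So $\Psi_f$ has a nontrivial zero over ${\cal K}$.

Regard $\Psi_f$ as a quadratic form on ${\cal O}^4$ with values in ${\cal O}(26H)$. Let ${\cal L}$ be an isotropic line subbundle of largest degree, say $-e$. By the Riemann--Roch theorem, a bundle of rank $r$ and degree $m$ has a line subbundle of degree at least $m/r-g$. So ${\cal O}^4/{\cal L}$ has a line subbundle ${\cal M}$ of degree at least $e/3-g$. Let ${\cal E}$ be its preimage, a bundle of rank 2.

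On ${\cal E}$ the form is the product of the projection ${\cal E}\to{\cal M}$ and a linear map ${\cal E}\to{\cal M}^{-1}(26H)$. If this map is nonzero, its kernel is isotropic and has degree at least
$$-e+2\deg{\cal M}-26n\geqslant-e/3-2g-26n.$$
If it is zero, then every line subbundle of ${\cal E}$ is isotropic, and one of them has degree at least $-e/3-3g/2$. In both cases $e\leqslant e/3+2g+26n$, whence $e\leqslant42n$.

The bundle ${\cal L}(43H)$ has degree at least $g$, so it has a nonzero section $x\in L_{43}^4$. This section vanishes at no more than $43n$ points of $\Omega$. The bundle ${\cal L}(87H)$ has degree at least $43n+2g$, so it has a section $x'\in L_{87}^4$ that is nonzero at each of these points. Both $x$ and $x'$ are zeros of $\Psi_f$.
\end{proof}

\end{document}
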